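# Superpolynomial lower bounds for matrix factorizations and exponential bounds for Ulrich bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buchweitz, Greuel and Schreyer conjectured in 1987 that a nontrivial matrix factorization of an isolated hypersurface singularity in $n$ variables has size exponential in $n$. The general lower bounds known so far are linear. In characteristic $p$ we prove a lower bound of order $\exp(c\sqrt{n/p})$, with $c$ an absolute constant, for every such singularity. We also prove an exponential bound for forms of fixed degree. In every characteristic, we prove that an Ulrich bundle on a smooth $m$-dimensional hypersurface of any degree at least $2$ has rank at least $1.045^m/90$.

## 1. Introduction

Let $S$ be a regular Noetherian ring and $f\in S$. A *matrix factorization* of $f$ of size $r$ is a pair of $r\times r$ matrices with $\varphi\psi=\psi\varphi=f\cdot I$. Equivalently, it is an odd endomorphism $D$ of $E=S^r\oplus S^r$ with $D^2=f$. The algebra
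$$A=\operatorname{End}_S(E),\qquad \partial a=Da-(-1)^{|a|}aD,$$
is a $\mathbb Z/2$-graded dg algebra. The *support* of the factorization is the support of $H(A)$, and the factorization is *nontrivial* if $H(A)\ne0$. For $f\neq 0$ the support lies in the singular locus of $S/(f)$. If moreover $S$ is local, the cokernels of the nontrivial factorizations are exactly the nonfree maximal Cohen–Macaulay (MCM) modules over $S/(f)$ [Ei].

Suppose $S$ is local of dimension $n$ and $S/(f)$ is a domain with an isolated singularity. The conjecture of Buchweitz, Greuel and Schreyer [BGS] predicts that nonfree MCM modules have rank at least $2^{\lfloor (n-3)/2\rfloor}$. Hence nontrivial factorizations should have size
$$r\ge 2^{\lfloor (n-1)/2\rfloor};$$
see [BW] for this version. The projective version predicts rank at least $2^{\lfloor (m-1)/2\rfloor}$ for nonsplit arithmetically Cohen–Macaulay (ACM) bundles on a smooth hypersurface of dimension $m$. This includes Ulrich bundles in degree at least $2$.

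### Previous results

The conjecture is known for quadrics and simple singularities [Kn] and for generic forms of given degree and strength [Er]. It is also known for ACM bundles of rank at most three in characteristic zero (see [Tr]). For arbitrary $f$, the bounds known to me are linear in every characteristic: Bruns [Br] gives rank at least $(n-2)/2$, and hence $r\ge n-2$.

More is known for Ulrich bundles on smooth complex hypersurfaces of dimension $m$ and degree $d$.

* Bläser, Eisenbud and Schreyer [BES] proved that the rank is at least $\sqrt{m+2}-1$.
* Lopez, Raychaudhury and Takahashi [LRT] improved this for $m\geq 43$ to $m-1$ or $m-2$, according to parity.
* Dhillon, Ramanathan and Visscher [DRV] proved that the rank is divisible by $\prod_{p\mid d}p^{\lfloor s/(p-1)\rfloor}$, where $s=\lfloor (m-1)/2\rfloor$. This gives the conjectured bound for even $d$ and an exponential bound for each fixed $d$. It gives nothing when all prime factors of $d$ exceed $s+1$.

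So the best bound valid in all degrees was linear here too.

### New results

**Theorem A.** *Let $S$ be a regular Noetherian ring of prime characteristic $p$, and let $f\in S$ be arbitrary. Suppose that the support of a matrix factorization of $f$ of size $r$ has an irreducible component of codimension $n\ge1$. Then for every power $q\ge 1$ of $p$ and every integer $t\ge1$,*
$$\Big(\frac{qt}{n}\Big)^{n}\le(4r^2+1)^{\,q+t-1}.\tag{1}$$
*Consequently*
$$r\ \ge\ B_p(n):=\frac1{\sqrt5}\exp\Big(\frac{\sqrt{pn}}{e\,(p+1)}\Big).$$

No grading is assumed, and the bound does not depend on $f$.

**Theorem B.** *Let $k$ have characteristic $p$, and let $f\in k[x_1,\dots,x_n]$ be a form of degree $d\ge2$ defining a smooth projective hypersurface. Every nontrivial matrix factorization of $f$ over $k[[x_1,\dots,x_n]]$ has size*
$$r\ge \tfrac12\exp\Big(\frac{n}{e\,p\,d}\Big).$$

**Theorem C.** *Let $X\subset\mathbb P^{m+1}$, $m\geq1$, be a smooth hypersurface of degree at least $2$ over any field. Every nonzero Ulrich bundle on $X$ has rank at least $1.045^{\,m}/90$.*

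**Corollary D.** *Let $S$ be a regular local ring of characteristic $p$.*

1. *Let $f\ne0$, and suppose that the singular locus of $S/(f)$ has codimension $n$ in $\operatorname{Spec}S$. Every nonfree MCM module over $S/(f)$ needs at least $B_p(n)$ generators. If $f$ is irreducible, its rank is at least $B_p(n)/\operatorname{ord}(f)$.*
2. *If $\dim S=n\geq1$, a square-zero $r\times r$ matrix over $S$ with nonzero homology of finite length has $r\ge B_p(n)$.*
3. *A nonsplit ACM bundle on a smooth hypersurface of degree $d\geq 2$ in $\mathbb P^{n-1}$, $n\geq3$, in characteristic $p$ has rank at least $\frac1{2d}\exp\big(\frac n{epd}\big)$.*

These results settle two weaker forms of the conjecture. In each positive characteristic, factorizations of size polynomial in $n$ do not exist. In all characteristics, the Ulrich complexity of smooth hypersurfaces is at least exponential in the dimension, uniformly in the degree.

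**The conjectured sharp bound is not proved here.** Theorem A says nothing in characteristic zero, and our estimates overtake the linear ones only in large dimension. For Theorem C, $m\ge 230$ suffices.

### Method

One step of our argument resembles an idea of Babalic, Doryn, Lazaroiu and Tavakol [BDLT]. They compute the cohomology of a factorization in a large model, the twisted Dolbeault complex. On a Stein manifold, Cartan's Theorem B collapses this model onto the holomorphic one.

We use a similar algebraic collapse quantitatively. Our large model is the twisted Čech complex of a blow-up, where local contracting homotopies with controlled poles can be glued. Collapsing it shows that every cycle vanishing to sufficiently high order is a boundary. This bounds the homology of all tensor powers of $A$ from above (§§3–4), and a Tate construction bounds it from below (§5). Theorems B and C use the same comparison, with other vanishing statements producing the upper bound.

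Comparing two estimates on tensor powers is Walker's method for total Betti numbers [W]. VandeBogert [V] used a Tate construction to prove the bound $2^n$ in characteristic $2$ for differential modules *with a free flag*. The flag supplies his upper estimate, and it cannot be dropped: the matrix $\left(\begin{smallmatrix}xy&-x^2\\y^2&-xy\end{smallmatrix}\right)$ over $k[[x,y]]$ has homology $k$ (see [ABI]). The complex $A$ comes with no flag, and §§3–4 provide the substitute.

## 2. Preliminaries

To prove Theorem A, localize at the generic point of the given component, complete, and extend the residue field. These base changes are flat. So in §§2–5 we assume
$$S=k[[x_1,\dots,x_n]],\qquad k=\bar k,\quad \operatorname{char}k=p,$$
and that $H(A)$ is nonzero of finite length. Let $\mathfrak m$ be the maximal ideal and $K$ the fraction field of $S$. Put $N=\operatorname{rank}A=4r^2$.

Unless stated otherwise, complexes are $\mathbb Z/2$-graded, and tensor products are over $S$ with the Koszul sign rule. We write $h(X)$ for the length of $H(X)$.

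We use the following standard facts.

* **(Kunz [Ku].)** Frobenius is flat on $S$. Hence, if $Q$ is a power of $p$ and $X^{(Q)}$ is the base change of $X$ along $g\mapsto g^Q$, then $h(X^{(Q)})=Q^nh(X)$.
* **(Lech [Le].)** An $\mathfrak m$-primary ideal $\mathfrak a$ has Hilbert–Samuel multiplicity $\operatorname{mult}(\mathfrak a)\le n!\operatorname{len}(S/\mathfrak a)$.
* **(Briançon–Skoda, Lipman–Sathaye [LS].)** If $\mathfrak q$ has $n$ generators, the integral closure of $\mathfrak q^{j+n}$ lies in $\mathfrak q^j$.
* **([HS, Chapters 6 and 8].)** An element $g$ is integral over an ideal $I$ if and only if $v(g)\ge v(I)$ for all valuations $v$. Every $\mathfrak m$-primary ideal is integral over a subideal generated by $n$ elements.

Here and below, a *valuation* $v$ is the valuation of a discrete valuation ring $V$ with $S\subset V\subset K$.

**Lemma 2.1.** *Let $X$ be a finite free complex over a regular local ring. If $X$ is acyclic, it is contractible. If $h(X)<\infty$, some power of the maximal ideal acts null-homotopically on $X$.*

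*Proof.* If $X$ is acyclic, its modules of cycles are arbitrarily high syzygies. They are therefore free, and $X$ splits. If $h(X)<\infty$, it follows that $X$ is contractible at every nonmaximal prime. So $H(\operatorname{End}X)$ has finite length. ∎

**Lemma 2.2.** *Let $G$ and $Y$ be finite free complexes with $h(Y)<\infty$. For $\lambda\in k$, let $G_\lambda$ be $G$ with its differential multiplied by $\lambda$. For all but finitely many $\lambda$,*
$$h(G_\lambda\otimes Y)\le\operatorname{rank}(G)\,h(Y).$$

*Proof.* Let $M$ be the homology of $(G\otimes Y)[z]$ with differential $z\,\partial_G\otimes1+1\otimes\partial_Y$. It is finitely generated over $S[z]$. Lemma 2.1 applied to $Y$ shows that it is killed by a power of $\mathfrak m$. So $M$ is finitely generated over $k[z]$. The long exact sequence for multiplication by $z-\lambda$ gives
$$h(G_\lambda\otimes Y)=\dim_k M/(z-\lambda)M+\dim_k\ker(z-\lambda\mid M).$$
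This is at least $\operatorname{rank}_{k[z]}M$ for every $\lambda$, with equality for all but finitely many $\lambda$. At $\lambda=0$ it equals $\operatorname{rank}(G)\,h(Y)$. ∎

## 3. The upper bound: collapsing a twisted Čech complex

The complex $A\otimes K$ is acyclic. For a valuation $v$, the least pole order of a contraction is
$$\tau(v)=\min\{v(g):\ g\in V,\ \ g\cdot 1\in\partial(A\otimes V)\}\ \in\mathbb Z_{\ge0}.$$

**Proposition 3.1.** *Let $t\ge1$, and let $\mathfrak a$ be an $\mathfrak m$-primary ideal with $v(\mathfrak a)\ge t\,\tau(v)$ for every valuation $v$. Let $X$ be a left dg $A$-module that is finite free over $S$. Then*
$$h(X)\le \operatorname{rank}(X)\,\Big(\frac nt\Big)^n\operatorname{len}(S/\mathfrak a).$$

*Proof.* Note that $h(X)<\infty$, since $H(X)$ is a finitely generated $H(A)$-module.

**Step 1: local contractions.** Let $\rho$ be the rank over $K$ of the matrix of $\partial:A_{\rm odd}\to A_{\rm even}$, and let $\mathfrak b$ be its ideal of $\rho\times\rho$ minors. Append the column representing $1\in A_{\rm even}$, and let $\mathfrak c$ be the ideal of $\rho\times\rho$ minors of the enlarged matrix. The new column lies in the $K$-span of the old ones. We need three facts.

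(a) *For each $b\in\mathfrak b$ there is $a\in\mathfrak cA_{\rm odd}$ with $\partial a=b\cdot1$.* By linearity we may assume that $b$ is a nonzero minor. Its columns then form a basis of the column space over $K$, and Cramer's rule gives $a$.

(b) *The ideal $\mathfrak b$ is $\mathfrak m$-primary.* At a nonmaximal prime $A$ is split exact, so $\mathfrak b$ is the unit ideal there. If $\mathfrak b=S$, then (a) would give $H(A)=0$.

(c) *We have $v(\mathfrak b)\le v(\mathfrak c)+\tau(v)$.* Indeed, if $g\cdot 1$ is a $V$-linear combination of the old columns, then $g\mathfrak c\subset\mathfrak bV$ by multilinearity of minors.

Choose $\mathfrak q=(b_1,\dots,b_n)\subset\mathfrak b$ with $\mathfrak b$ integral over $\mathfrak q$. Then $b_1,\dots,b_n$ is a regular sequence, and $v(\mathfrak q)=v(\mathfrak b)$ for all $v$. Choose $a_i\in\mathfrak cA_{\rm odd}$ with $\partial a_i=b_i\cdot 1$. For a power $Q$ of $p$, let $a_i^{(Q)}\in\mathfrak c^QA^{(Q)}$ be the image of $a_i$, and put
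$$s_i=b_i^{-Q}a_i^{(Q)}\in A^{(Q)}\otimes K .$$
These elements are odd and satisfy $\partial s_i=1$.

**Step 2: an ideal that absorbs the poles.** Put $\mu=\lceil nQ/t\rceil$ and $J=\mathfrak q^n\mathfrak a^\mu$. For $1\le j\le n$ and every $v$, fact (c) gives
$$v(\mathfrak a^\mu\mathfrak c^{jQ})\ge jQ\,\big(\tau(v)+v(\mathfrak c)\big)\ge jQ\,v(\mathfrak q).$$
So $J\mathfrak c^{jQ}$ lies in the integral closure of $\mathfrak q^{jQ+n}$. By Briançon–Skoda,
$$J\,\mathfrak c^{jQ}\subset\mathfrak q^{jQ}\qquad(1\le j\le n).\tag{2}$$

**Step 3: every cycle $z\in JX^{(Q)}$ is a boundary in $X^{(Q)}$.** Let $Y$ be the blow-up of $\mathfrak q$, covered by the charts $U_i=\operatorname{Spec}S[\mathfrak q/b_i]$. It is a flat base change of the blow-up of the origin in $\mathbb A^n_k$, via $(b_1,\dots,b_n)$. Hence $H^0(Y,\mathcal O_Y)=S$ and the higher cohomology vanishes. That is, the augmented Čech complex
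$$0\to \check C^{-1}=S\xrightarrow{\ \delta\ }\check C^0\xrightarrow{\ \delta\ }\cdots\xrightarrow{\ \delta\ }\check C^{n-1}\to0$$
is exact. It stays exact after tensoring with the free module $X^{(Q)}$. We let $\partial$ act componentwise, so that it commutes with $\delta$.

Put $w^{-1}=z$, and for $i_0<\dots<i_j$ put
$$w^j_{i_0\dots i_j}=s_{i_0}\cdots s_{i_j}\,z .$$
By (2), the coordinates of this element lie in $\mathfrak q^{(j+1)Q}/(b_{i_0}\cdots b_{i_j})^Q$. They are therefore regular on $U_{i_0}\cap\dots\cap U_{i_j}$, and $w^j\in\check C^j\otimes X^{(Q)}$. Since $\partial s_i=1$ and $\partial z=0$, the Leibniz rule gives
$$\partial w^j=\delta w^{j-1}\qquad(0\le j\le n-1).$$

By descending induction on $j$ we construct $y^j\in\check C^j\otimes X^{(Q)}$ with $\delta(w^j-\partial y^j)=0$. Take $y^{n-1}=0$. Given $y^j$ with $j\geq0$, exactness provides $y^{j-1}$ with $\delta y^{j-1}=w^j-\partial y^j$. Then
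$$\delta(w^{j-1}-\partial y^{j-1})=\partial w^j-\partial(w^j-\partial y^j)=0 .$$
In degree $-1$ the map $\delta$ is injective, so $z=\partial y^{-1}$.

**Step 4: counting lengths.** By Step 3, the map $H(X^{(Q)})\to H(X^{(Q)}/JX^{(Q)})$ is injective. Fix $c$, independent of $Q$, with $\mathfrak a^c\subset\mathfrak q^n$. Then
$$Q^nh(X)\le\operatorname{rank}(X)\operatorname{len}(S/\mathfrak a^{\mu+c})=\operatorname{rank}(X)\,\frac{\operatorname{mult}(\mathfrak a)}{n!}\Big(\frac{nQ}t\Big)^n+O(Q^{n-1}).$$
Divide by $Q^n$, let $Q\to\infty$, and apply Lech's inequality. ∎

The use of a blow-up covered by $n$ charts follows the geometric proofs of the Briançon–Skoda theorem [LT].

## 4. An ideal of small colength

**Proposition 4.1.** *For every integer $t\ge1$ there is an $\mathfrak m$-primary ideal $\mathfrak a$ with $v(\mathfrak a)\ge t\,\tau(v)$ for all valuations $v$ and*
$$\operatorname{len}(S/\mathfrak a)\le\frac{(N+1)^t}{N}\,h(A).$$

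*Proof.* For $\lambda\in k^\times$, let $B_\lambda$ be $A$ with its parity reversed and with differential $\lambda\partial$. Thus $h(B_\lambda)=h(A)$. Let $C_\lambda=S\oplus B_\lambda$, with differential $(g,a)\mapsto(0,\ g\cdot1+\lambda\partial a)$. There is an exact sequence of complexes
$$0\to B_\lambda\to C_\lambda\to S\to0 .$$

Since $k$ is infinite, Lemma 2.2 lets us choose $\lambda_1,\dots,\lambda_t\in k^\times$ successively so that $B_I=\bigotimes_{i\in I}B_{\lambda_i}$ satisfies
$$h(B_I)\le N^{|I|-1}h(A)\qquad\text{for all }\ \emptyset\ne I\subset\{1,\dots,t\}.$$
Put $C=C_{\lambda_1}\otimes\dots\otimes C_{\lambda_t}$. Let $\varepsilon:C\to S$ be the tensor product of the projections, and let $\mathfrak a$ be the image of $H(C)\to S$.

*The colength.* The complex $\ker\varepsilon$ has a finite filtration whose quotients are the $B_I$ with $I\neq\emptyset$. The long exact sequence embeds $S/\mathfrak a$ in $H(\ker\varepsilon)$. Hence
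$$\operatorname{len}(S/\mathfrak a)\le\sum_{I\ne\emptyset}N^{|I|-1}h(A)\le\frac{(N+1)^t}N\,h(A).$$
Also $\varepsilon$ factors through $C_{\lambda_1}$, so $\mathfrak a$ annihilates the nonzero class $1\in H(A)$. Thus $\mathfrak a$ is a proper ideal, and hence $\mathfrak m$-primary.

*The valuations.* Let $\pi$ be a uniformizer of $V$. By the definition of $\tau$, every cycle of $C_{\lambda_i}\otimes V$ projects into $\pi^{\tau(v)}V$. By Smith normal form,
$$C_{\lambda_i}\otimes V=F_i\oplus T_i,$$
where $F_i$ has zero differential and $T_i\otimes_VK$ is acyclic. Therefore $C\otimes V$ is the direct sum of $F_1\otimes_V\dots\otimes_VF_t$ and a complex with torsion homology. The first summand maps into $\pi^{t\tau(v)}V$, and torsion classes map to zero in $V$. So $\mathfrak a\subset\pi^{t\tau(v)}V$. ∎

## 5. The lower bound

**Proposition 5.1.** *If $X$ is a finite free complex with $h(X)<\infty$, then $h(X^{\otimes p})\ge p^nh(X)$.*

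For $p=2$ this is due to VandeBogert [V], who also announces a related topological bound for odd $p$, joint with Walker. Exactness of the Tate construction on $p$-th tensor powers appears in [NS, III.1]. We give a direct proof for all $p$.

*Proof.* Let $G=\langle\sigma\rangle$ be cyclic of order $p$, and put $\nu=1+\sigma+\dots+\sigma^{p-1}$. For a complex $C$ of $kG$-modules, define a differential $k[[u]]$-module by
$$T^+C=C[[u]]^2,\qquad (a,b)\mapsto\big(\partial a+u\nu b,\ (\sigma-1)a-\partial b\big),$$
and put $TC=T^+C[1/u]$. The functor $T$ preserves short exact sequences. It has three further properties.

**(T1)** *If $\dim_kH(C)<\infty$, then $\dim_{k((u))}H(TC)\le2\dim_kH(C)$.*

The quotient $T^+C/u$ is a cone of $\sigma-1$, so its homology has dimension at most $2\dim H(C)$. Choose at most this many cycles $z_i\in T^+C$ whose classes span the image of $H(T^+C)\to H(T^+C/u)$. Every cycle is then a $k$-linear combination of the $z_i$, plus a boundary, plus $u$ times a cycle. Iterating and summing $u$-adically shows that the $z_i$ generate $H(T^+C)$ over $k[[u]]$.

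**(T2)** *If $C=kG\otimes_kC'$ is induced, then $TC$ is acyclic.*

The periodic complex on $kG$ with maps $\sigma-1$ and $\nu$ is exact. So there are $k$-linear endomorphisms $\alpha,\beta$ of $kG$ with
$$\alpha(\sigma-1)+\nu\beta=1=(\sigma-1)\alpha+\beta\nu.$$
The map $(a,b)\mapsto(\alpha b,\ u^{-1}\beta a)$ contracts $TC$.

**(T3)** *Let $W$ be a graded vector space with zero differential and a homogeneous basis $\{w\}$. Let $W'\subset W^{\otimes_kp}$ be the span of the tensors $w^{\otimes p}$. For the cyclic action of $G$, the inclusion induces $W'((u))^2\cong H(T(W^{\otimes_kp}))$.*

Indeed, $G$ acts trivially on $W'$, because $(-1)^{p-1}=1$ in $k$. The other basis tensors span an induced module.

Now let $X$ be any finite free complex. Let $G$ act cyclically on $P_k(X)=X^{\otimes_kp}$ and on $P_S(X)=X^{\otimes_Sp}$. Write $y\mapsto\bar y$ for the natural map $P_k(X)\to P_S(X)$. Define a natural equivariant chain map
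$$\theta_X:\ \bigoplus_{\gamma\in\{0,\dots,p-1\}^n}P_k(X)\longrightarrow P_S(X),\qquad(y_\gamma)\mapsto\sum_\gamma x^\gamma\,\bar y_\gamma .$$
Call $X$ *good* if $T\theta_X$ is a quasi-isomorphism. We show that every $X$ is good.

1. *The complex $S$, in either parity, is good.* If $\{w\}$ is a $k$-basis of $S$, then $\{x^\gamma w^p\}$ is also a $k$-basis, since $k$ is perfect. Apply (T3).

2. *Acyclic complexes are good.* They are contractible by Lemma 2.1, so both tensor powers are acyclic. Apply (T1).

3. *If two terms of an exact sequence $0\to X'\to X\to X''\to0$ of finite free complexes are good, so is the third.* Let $P$ be $P_k$ or $P_S$. Filter $P(X)$ by the number of tensor factors lying in $X'$. The two extreme quotients are $P(X')$ and $P(X'')$. The others are induced, because $G$ acts freely on the nonempty proper subsets of $\mathbb Z/p$. By (T2), the map $T(P(X)/P(X'))\to TP(X'')$ is a quasi-isomorphism. We obtain long exact sequences for $TP_k$ and $TP_S$ that are compatible with $\theta$, and the five lemma applies.

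4. *Every $X$ is good.* Choose a finite free complex $F$ with zero differential and a map $F\to X$ inducing a minimal surjection onto $H(X)$. By items 1 and 3, $X$ is good if the cone of this map is good. The homology of the cone is the first syzygy of $H(X)$. After at most $n+1$ such steps we reach an acyclic complex.

Finally, suppose $h(X)<\infty$. Over $k$, the complex $X$ is the direct sum of $H(X)$ and a contractible complex. So $H(X)^{\otimes_kp}\to P_k(X)$ is an equivariant injection with acyclic cokernel. By (T1) and (T3), $H(TP_k(X))$ has dimension $2h(X)$. Since $X$ is good, (T1) gives
$$2p^nh(X)=\dim_{k((u))}H(TP_S(X))\le2h(X^{\otimes p}).\qquad∎$$

Iterating, we obtain for every power $q$ of $p$
$$q^nh(A)\le h(A^{\otimes q}).\tag{3}$$

## 6. Proofs of Theorems A and B and Corollary D

**Proof of Theorem A.** The complex $A^{\otimes q}$ has rank $N^q$ and is a dg $A$-module through its first factor. Apply Proposition 3.1 to it, with the ideal of Proposition 4.1. Together with (3), this gives
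$$q^nh(A)\ \le\ h(A^{\otimes q})\ \le\ N^q\Big(\frac nt\Big)^n\,\frac{(N+1)^t}N\,h(A).$$
Cancelling $h(A)>0$ yields (1).

Put $y=e\sqrt n$. Choose a power $q\geq1$ of $p$ with $y/\sqrt p\le q<y\sqrt p$, and let $t=\lceil y^2/q\rceil$. Then $qt/n\ge e^2$ and
$$q+t-1\le q+y^2/q\le y\,(p+1)/\sqrt p .$$
So (1) gives
$$\ln(4r^2+1)\ge\frac{2\sqrt{pn}}{e\,(p+1)}.$$
Since $4r^2+1\le5r^2$, we get $r\ge B_p(n)$. ∎

**Proof of Theorem B.** We may assume $k=\bar k$. Differentiating $D^2=f$ shows that each partial derivative of $f$ is a boundary in $A$. So is $f$ itself: it is the boundary of the odd endomorphism with components $\varphi$ and $0$.

By smoothness, $f$ and its partial derivatives generate an $\mathfrak m$-primary ideal. Hence $0<h(A)<\infty$. This ideal is generated in degrees at most $d$, so it contains a regular sequence $g_1,\dots,g_n$ of forms of degree $d$.

Let $X=A^{\otimes q}$, and let $\mathcal K$ be the Koszul complex of the $g_i$. Each $g_i$ is null-homotopic on $X$, so $h(X\otimes\mathcal K)=2^nh(X)$. On the other hand, $\mathcal K$ is a bounded resolution of $S/(g)$. So $X\otimes\mathcal K$ is quasi-isomorphic to $X/(g)X$, which has length $N^qd^n$. With (3), we obtain
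$$(2q/d)^n\le N^q .$$
Choose $q$ with $ed/2\le q<ped/2$. Then $\ln(4r^2)\ge 2n/(epd)$. ∎

**Proof of Corollary D.** Let $M$ be a nonfree MCM module over $S/(f)$ with $r$ minimal generators. Its minimal $S$-presentation $\varphi$ belongs to a nontrivial factorization of size $r$ [Ei]. Every component of the support has codimension at least $n$, so $r\ge B_p(n)$.

If $f$ is irreducible, then $\det\varphi$ is a unit times $f^{\operatorname{rank}M}$. The entries of $\varphi$ lie in the maximal ideal, so $r\le\operatorname{rank}(M)\operatorname{ord}(f)$. This proves part 1.

For part 2, apply Theorem A with $f=0$ and with $\varphi=\psi$ the given matrix. Its support is the closed point, by Lemma 2.1.

For part 3, apply the inequality $r\le d\cdot\operatorname{rank}M$ and Theorem B to the completed module of twisted global sections. ∎

## 7. Ulrich bundles: proof of Theorem C

We may assume that the ground field is algebraically closed. Let $X$ have degree $d\geq2$, let $\mathcal E$ be an Ulrich bundle of rank $a\geq1$, and put $r=ad$. The Ulrich condition is equivalent to the existence of a resolution
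$$0\to\mathcal O_{\mathbb P^{m+1}}(-1)^r\xrightarrow{\ \varphi\ }\mathcal O_{\mathbb P^{m+1}}^r\to\mathcal E\to0$$
(see [Be]). Unwinding the associated factorization $(\varphi,\psi)$ on $X$ gives an exact complex [Ei]
$$\cdots\to\mathcal O_X(-d-1)^r\xrightarrow{\varphi}\mathcal O_X(-d)^r\xrightarrow{\psi}\mathcal O_X(-1)^r\xrightarrow{\varphi}\mathcal O_X^r\to\mathcal E\to0,\tag{4}$$
and $\psi$ induces an embedding $\mathcal E\subset\mathcal O_X(d-1)^r$.

Fix a prime $\ell\in\{19,23\}$ different from the characteristic, and put $\mathcal W=\mathcal E^{\otimes\ell}$.

**Step 1: vanishing.** The $j$-th term of the resolution (4) is a sum of line bundles $\mathcal O_X(-b)$ with $b\le jd/2$. Since $\mathcal E$ is locally free, the $\ell$-th tensor power of this resolution is a resolution $\mathcal G_\bullet$ of $\mathcal W$ with the same property.

For $i\geq1$, the group $H^i(\mathcal W(t))$ vanishes if $H^{i+j}(\mathcal G_j(t))=0$ for all $j\ge0$. The bundles $\mathcal O_X(s)$ have no intermediate cohomology, and $H^m(\mathcal O_X(s))=0$ for $s\ge d-m-1$. So only $j=m-i\leq m-1$ matters, and
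$$H^i(\mathcal W(t))=0\qquad\text{for }i>0,\quad t\ge t_0:=\lceil(m+1)(d-2)/2\rceil.\tag{5}$$

Some projection of $\mathcal O_X(d-1)^r$ onto $a$ of its summands is generically an isomorphism on $\mathcal E$. Hence $\mathcal W$ embeds as a subsheaf of $\mathcal O_X(\ell(d-1))^{\oplus a^\ell}$. Since $h^0(\mathcal O_X(s))\le d\binom{s+m}m$ for $s\geq0$, we get, for $t\geq 0$,
$$h^0(\mathcal W(t))\le r\,a^{\ell-1}\binom{t+\ell(d-1)+m}{m}.\tag{6}$$

**Step 2: the Adams operation.** We use Atiyah's cyclic description of Adams operations [At]. Decompose $\mathcal W=\bigoplus_{\omega^\ell=1}\mathcal W_\omega$ into eigenbundles for the cyclic permutation. Fix $\omega\ne1$ and put
$$P(t)=\chi(\mathcal W_1(t))-\chi(\mathcal W_\omega(t)).$$
By (5),
$$|P(t)|\le h^0(\mathcal W(t))\qquad(t\ge t_0).\tag{7}$$

By the splitting principle,
$$\operatorname{ch}\mathcal W_1-\operatorname{ch}\mathcal W_\omega=\sum_j\ell^j\operatorname{ch}_j\mathcal E.$$
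Indeed, nonconstant $\ell$-tuples of indices of Chern roots form free orbits and contribute equally to all eigenbundles. Constant tuples contribute only to $\mathcal W_1$.

Let $\eta$ be the hyperplane class, and let $R(z)$ be a rational function regular at $z=1$. For $t\geq0$, the number
$$\int_XR(e^{-\eta})\,e^{t\eta}\operatorname{td}(X)$$
is the coefficient of $z^t$ in the polar part at $z=1$ of $R(z)(1-z^d)/(1-z)^{m+2}$. For polynomial $R$, this is Riemann–Roch for the twists of $\mathcal O_X$. The general case follows because both sides depend only on $R$ modulo $(1-z)^{m+1}$.

The Hilbert polynomial of $\mathcal E$ is $r\binom{t+m}m$. This is also the polynomial obtained from
$$R(z)=r\,\frac{1-z}{1-z^d}$$
(compare [LRT], [DRV]). Since $\operatorname{td}(X)$ is an invertible polynomial in $\eta$, the classes $\operatorname{ch}\mathcal E$ and $R(e^{-\eta})$ have the same intersection numbers with all powers of $\eta$. Multiplying the degree $j$ component by $\ell^j$ replaces $R(z)$ by $R(z^\ell)$. So $P(t)$ is the coefficient of $z^t$ in the polar part at $z=1$ of
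$$F(z)=\frac{r\,(1-z^\ell)(1-z^d)}{(1-z^{\ell d})(1-z)^{m+2}}=\sum_{t\ge0}c_tz^t .$$

**Step 3: a large oscillating term.** The function $F$ vanishes at infinity. Its poles other than $1$ are simple and lie at $\ell d$-th roots of unity. Partial fractions give, for $t\ge0$,
$$c_t-P(t)=\sum_{\zeta^{\ell d}=1,\ \zeta\ne1}\beta_\zeta\,\zeta^{-t},\qquad\beta_\zeta=\frac{r\,(1-\zeta^\ell)(1-\zeta^d)}{\ell d\,(1-\zeta)^{m+2}} .$$

Take $\zeta=\exp(2\pi i/\ell d)$. Then $|1-\zeta|\le2\pi/(\ell d)$, $|1-\zeta^\ell|\ge4/d$ and $|1-\zeta^d|\ge4/\ell$. The number $\beta_\zeta$ is the average of $(c_t-P(t))\zeta^t$ over any $\ell d$ consecutive nonnegative integers. So there is an integer $t$ with $t_0\le t<t_0+\ell d$ and
$$|c_t-P(t)|\ge|\beta_\zeta|\ge\frac{4r}{\pi^2}\Big(\frac{\ell d}{2\pi}\Big)^m.\tag{8}$$

On the other hand,
$$F(z)=\frac r{(1-z)^m}\cdot\frac{(1+z+\dots+z^{\ell-1})(1+z+\dots+z^{d-1})}{1-z^{\ell d}} .$$
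The numerator of the last fraction has degree less than $\ell d$. So all Taylor coefficients of that fraction lie in $[0,\ell]$, and
$$0\le c_t\le r\ell\binom{t+m}m.\tag{9}$$

**Step 4: comparison.** For the integer $t$ in (8) we have $t+\ell(d-1)+m\le\frac d2(m+4\ell+1)$. Using $y^m/m!\le e^y$, we get
$$\binom{t+\ell(d-1)+m}m\le\Big(\frac d2\Big)^me^{m+4\ell+1}.$$
Combining (6)–(9) and dividing by $r$ gives
$$\frac4{\pi^2}\Big(\frac{\ell d}{2\pi}\Big)^m\le(a^{\ell-1}+\ell)\Big(\frac d2\Big)^me^{m+4\ell+1}.$$
The degree $d$ cancels. Since $a^{\ell-1}+\ell\le(\ell+1)a^{\ell-1}$,
$$a\ \ge\ \Big(\frac{4\,e^{-4\ell-1}}{\pi^2(\ell+1)}\Big)^{\frac1{\ell-1}}\ \Big(\frac{\ell}{\pi e}\Big)^{\frac m{\ell-1}} .$$
For both $\ell=19$ and $\ell=23$, the first factor exceeds $1/90$, and $(\ell/\pi e)^{1/(\ell-1)}>1.045$. ∎
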